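# The sharp σₖ Sobolev trace inequality: a proof of the Case–Wang conjectures, with stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Case and Wang conjectured a sharp fully nonlinear Sobolev trace inequality for the $\sigma_k$-curvature on the ball, and a Lebedev–Milin inequality in the critical dimension. We prove both conjectures, with their equality cases, for every $k$ and in every dimension. We also prove a sharp reverse inequality when $k$ exceeds half the dimension, and a global stability estimate for $k$-admissible metrics.

## 1. Introduction

Let $\mathbb B$ be the closed unit ball of $\mathbb R^N$, where $N=n+1$. Put $\Sigma=\partial\mathbb B$ and $\omega=|\Sigma|$. All metrics are smooth on $\mathbb B$ and conformal to $dx^2$.

For such a metric $g$, let $P$ be the Schouten endomorphism, $P^\top$ its tangential part on $\Sigma$, and $H$ the mean curvature, normalized so that $H=1$ for $dx^2$. The boundary curvature associated with $\sigma_k(g)=\sigma_k(P)$ is [Ch2, CW1]
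$$H_k=\sum_{j=0}^{k-1}\frac{(n-j)!}{(N-k)!\,(2k-2j-1)!!}\,H^{2k-2j-1}\sigma_j(P^\top).$$
For $dx^2$ it equals $h_k=\frac{n!}{(N-k)!\,(2k-1)!!}$. Set $\gamma=N-2k$ and
$$\alpha_g(\psi)=\int_{\mathbb B}\psi\,\sigma_k(g)\,dv_g+\oint_\Sigma\psi H_k\,d\sigma_g,\qquad \mathcal S_k(g)=\alpha_g(1),$$
$$\mathcal E(e^{2w}dx^2)=\int_0^1\alpha_{e^{2sw}dx^2}(w)\,ds,\qquad A(g)=\frac{\operatorname{Area}_g(\Sigma)}{\omega}.$$
Let $\mathcal K_l$ be the set of metrics with $\sigma_1(g),\dots,\sigma_l(g)\ge0$ and $H\ge0$.

**Theorem 1.** *Let $n\ge3$, $2\le k\le N$ and $g\in\mathcal K_{k-1}$.*

1. *If $2k<N$, then $\mathcal S_k(g)\ge h_k\omega\,A(g)^{\gamma/n}$.*
2. *If $2k=N$, then $\mathcal E(g)\ge\frac{h_k\omega}{n}\log A(g)$.*
3. *If $2k>N$, then $\mathcal S_k(g)\le h_k\omega\,A(g)^{\gamma/n}$.*

*In each case equality holds if and only if $g$ is flat.*

Parts 1 and 2 are Conjectures 1.1 and 1.2 of Case and Wang [CW2]. They assume in addition that $H_1,\dots,H_{k-1}>0$, where $H_1=H$. In part 2 we have $h_k/n=2^{(n+1)/2}/(n(n+1))$. The arXiv version of [CW2] prints the exponent as $(n+1)/n$, but scaling $dx^2$ forces the value given here.

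To treat the three cases together, put
$$\Lambda_0(a)=h_k\omega\,\frac{a^{\gamma/n}-1}{\gamma},\qquad \mathcal D=\mathcal E-\Lambda_0(A),$$
with $\Lambda_0(a)=\frac{h_k\omega}{n}\log a$ if $\gamma=0$. We have $\gamma\mathcal E=\mathcal S_k-h_k\omega$ (see §2.2), so each inequality says that $\mathcal D\ge0$.

Call $g$ *normalized* if $A(g)=1$ and $\oint x\,d\sigma_g=0$. Every metric can be normalized by a scaling and a Möbius map. The result is unique up to $O(N)$ and depends continuously on $g$, because the conformal barycenter is unique and continuous [DE].

**Theorem 2.** *Let $2\le k\le N/2$, and let $g=V^{-2}dx^2\in\mathcal K_k$ be normalized. Put $u=\frac{2k}{\gamma}(V^{-\gamma/(2k)}-1)$, or $u=-\log V$ if $\gamma=0$. Then, for some $c=c(n,k)>0$,*
$$\mathcal D(g)\ge c\,\min\Big\{1,\ \|u\|_{W^{1,2k}(\mathbb B)}^{2k}+\|u\|_{W^{1,2}(\Sigma)}^2\Big\}.$$

### Previous results

The case $k=1$ is due to Escobar [Es] and Beckner [Be]. In dimension two it is the Lebedev–Milin inequality [OPS].

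For $k=2$, Case and Wang [CW2] proved non-sharp inequalities and classified local minimizers for $n=3,4,5$. For general $k$, they showed that smooth admissible solutions of $\sigma_k=0$, $H_k=\text{const}>0$ are flat under a pinching condition [CW1]. The pinching was recently removed by Wu [Wu] for $k=2$ and by X. Chen and Wei [ChW] for all $k$. Liouville theorems with $\sigma_k>0$ appear in [We, CLL].

These classifications do not give the inequality, because no smooth minimizer was known to exist. The interior equation is degenerate, and the boundary condition is nonlinear and of second order. To my knowledge, the sharp inequality was open for every $k\ge2$, even on the smaller set $\mathcal K_k$.

On the closed sphere, the sharp inequalities were proved by Guan and Wang [GW] for $k$-admissible metrics, and by Ge, Wang and Wei [GWW] for $(k-1)$-admissible metrics. Stability on closed manifolds is treated in [FP, P, Wu].

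### Method

We start from the idea of Peteranderl [P]. Write $g=V^{-2}g_0$ and interpolate *affinely in $V$*. Such segments preserve admissibility, and superadditivity of the Newton tensor makes the energy coercively convex along them. A flow then reduces global statements to statements about critical points.

We extend this structure to the boundary term and add a device that removes the boundary. We double the metric to the sphere and replace the boundary area by an interior integral whose weight depends on $z/V$, where $z$ is the height above the equator. The ratio $z/V$ is invariant under Möbius maps of the hemisphere, so moving spheres applies to the regularized equation. No boundary estimates are needed.

## 2. Preliminaries

### 2.1. Algebra

Let $\Gamma_l=\{\sigma_1,\dots,\sigma_l>0\}$, and let $T_j=\partial\sigma_{j+1}/\partial P$ be the Newton tensor. We use the following standard facts [CNS, HS].

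- $\Gamma_l$ is an open convex cone containing the positive definite matrices. Its closure is $\{\sigma_1,\dots,\sigma_l\ge0\}$, and $\sigma_l=0$ on its boundary.
- On $\Gamma_l$, the function $\sigma_l^{1/l}$ is concave with positive definite derivative.
- On $\Gamma_{k-1}$, the quotient $\sigma_k/\sigma_{k-1}$ is concave with positive semidefinite derivative.
- The compression of a matrix in $\overline\Gamma_l$ to a hyperplane lies in $\overline\Gamma_{l-1}$.

Expanding in $s$ and using the last fact gives the case of superadditivity that we need:
$$T_j(P+sI)\ge s^jT_j(I)\qquad(P\in\overline\Gamma_{j+1},\ s\ge0).\tag{1}$$

### 2.2. Variational formulas

Bars denote intrinsic objects on $\Sigma$, and $\nu$ is the outer normal. The Gauss equation reads $\bar P=P^\top+\frac12H^2I$. Expanding the integrand below and using $\int_0^1\big(\frac{1-s^2}2\big)^jds=\frac{j!}{(2j+1)!!}$ gives
$$H_k=\int_0^H\sigma_{k-1}\big(\bar P-\tfrac{s^2}2I\big)\,ds.\tag{2}$$
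Put $T=T_{k-1}(P)$ and $S=\int_0^HT_{k-2}(\bar P-\frac{s^2}2I)\,ds$. On $\mathcal K_k$ the matrices in these integrals lie in $\overline\Gamma_{k-1}$. Hence, by (1), on $\mathcal K_k$ we have
$$H_k\ge0,\qquad T\ge0,\qquad S\ge s_kH^{2k-3}I,\qquad s_k:=\tfrac{2k-1}{n}h_k.\tag{3}$$
For $dx^2$ we have $T=0$ and $S=s_kI$.

If $\dot g=2\Upsilon g$, then [Ch2, CW1]
$$\begin{aligned}\dot\sigma_k&=-2k\Upsilon\sigma_k-\operatorname{div}(T\nabla\Upsilon),\\ \dot H_k&=-(2k-1)\Upsilon H_k+T(\nu,\nabla\Upsilon)-\overline{\operatorname{div}}(S\bar\nabla\Upsilon).\end{aligned}\tag{4}$$
Here is a verification valid for all $k\le N$. We have $\dot P=-2\Upsilon P-\nabla^2\Upsilon$, the analogous formula for $\bar P$, and $\dot H=-\Upsilon H+\partial_\nu\Upsilon$. The Newton tensors of the Codazzi tensors $P$ and $\bar P-\frac{s^2}2I$ are divergence free. Also $T(\nu,\nu)=\sigma_{k-1}(P^\top)$. For tangential $Y$, the Codazzi equation $P(\nu,Y)=-YH$ gives
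$$T(\nu,Y)=T_{k-2}(P^\top)(\bar\nabla H,Y)=(\overline{\operatorname{div}}S)(Y).$$
Differentiating $\sigma_k(P)$ and (2) now gives (4).

For fixed $\psi$, integration by parts in (4) yields
$$\dot\alpha_g(\psi)=\int T(\nabla\psi,\nabla\Upsilon)\,dv_g+\oint S(\bar\nabla\psi,\bar\nabla\Upsilon)\,d\sigma_g+\gamma\,\alpha_g(\psi\Upsilon).\tag{5}$$
This is symmetric in $\psi$ and $\Upsilon$. So $\alpha$ is a closed one-form and $\dot{\mathcal E}=\alpha_g(\Upsilon)$. Taking $\psi=1$ gives $\gamma\mathcal E=\mathcal S_k-h_k\omega$, and it follows that $\mathcal D(c^2g)=c^\gamma\mathcal D(g)$.

For a Möbius map $\Phi$ of the ball, $\mathcal E(\Phi^*g)-\mathcal E(g)$ has zero differential, so it is constant in $g$. The constant vanishes for reflections, since they are involutions, and reflections generate the group. Thus $\mathcal D$ is Möbius invariant. By Liouville's theorem the flat metrics are the metrics $c^2\Phi^*dx^2$, so they have $\mathcal D=0$.

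### 2.3. The inverse conformal factor

Until §6 we identify $\mathbb B$ conformally with the hemisphere $X=\{z\ge0\}$ of the round sphere $(\mathbb S^N,g_0)$, where $z=x_{N+1}$. We identify $g=V^{-2}g_0$ with $V$. Then
$$P=V\,W[V],\qquad W[V]=\nabla^2V+\frac{V^2-|\nabla V|^2}{2V}I,\qquad H=\partial_zV\ \text{ on }\Sigma.$$
We have $W[1]=I/2$, and $dx^2$ corresponds to $V=1+z$. The operator $W$ is homogeneous of degree one, and
$$W[U+V]=W[U]+W[V]+\frac{|U\nabla V-V\nabla U|^2}{2UV(U+V)}I.\tag{6}$$
This is the interpolation identity used in [P]. The linearization of $W$ is
$$DW_V[\varphi]=\nabla^2\varphi+\Big(\frac{V^2+|\nabla V|^2}{2V^2}\varphi-\frac{\nabla V\cdot\nabla\varphi}{V}\Big)I.\tag{7}$$

Since $H$ is linear in $V$, (6) shows that $\mathcal K_l$ is a convex cone. Let $\mathcal K_l^\circ$ be its $C^2$-open subset where $W\in\Gamma_l$ and $H>0$. If $V\in\mathcal K_l$ and $t>0$, then $V+t(2+z)\in\mathcal K_l^\circ$.

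Along a segment $V_t$, with $\psi=\dot V_t/V_t$, formula (5) gives
$$\begin{aligned}\mathcal E'&=-\alpha(\psi),\\ \mathcal E''&=\int T(\nabla\psi,\nabla\psi)\,dv+\oint S(\bar\nabla\psi,\bar\nabla\psi)\,d\sigma+(\gamma+1)\alpha(\psi^2),\end{aligned}\tag{8}$$
where everything is computed in the metric $V_t^{-2}g_0$.

In the ball model, $V$ is replaced by $V/(1+z)$, so the segments are the same. There $W[V]=D^2V-\frac{|DV|^2}{2V}I$, and (6) still holds. In particular, the ball-model factor is subharmonic whenever $\sigma_1\ge0$.

### 2.4. Regularized maximum

Fix a smooth even convex function $\chi$ with $\chi(s)=|s|$ for $|s|\ge1$. Set
$$\max{}_\eta(U,V)=\frac{U+V}2+\eta\,\chi\Big(\frac{U-V}{2\eta}\Big).$$
This lies between $\max(U,V)$ and $\max(U,V)+\eta$. It equals $\max(U,V)$ where $|U-V|\ge2\eta$.

Since $\chi-s\chi'\ge0$, at each point there are constants $a\in[0,1]$ and $c\ge0$ such that $aU+(1-a)V+c$ has the same 1-jet as $\max_\eta(U,V)$ and no larger Hessian. By (6), at that point
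$$W[\max{}_\eta(U,V)]\ge aW[U]+(1-a)W[V].$$
At a boundary point, the mean curvature is the same convex combination of the two mean curvatures. So $\max_\eta$ preserves the conditions $W\in\Gamma_l$ and $H>0$.

## 3. Moving spheres

We use a version of the method of moving spheres [LZ, LL] with centers on the equator. For $p\in\Sigma$ and $0\le\lambda<1$, put
$$r(x)=\frac{2(\lambda-x\cdot p)}{1-\lambda^2},\qquad \Phi(x)=\frac{x+rp}{1+\lambda r},\qquad V_\lambda=(1+\lambda r)\,V\circ\Phi.$$
The map $\Phi$ is the Möbius reflection in the sphere $\{x\cdot p=\lambda\}$. It preserves $X$, and $V_\lambda$ represents $\Phi^*g$. Moreover,
$$z/V_\lambda=(z/V)\circ\Phi.\tag{9}$$
Let $D_\lambda=\{r>0\}$. The quotient $q_\lambda=(V_\lambda-V)/r$ extends smoothly in $(x,\lambda)$ across $r=0$.

**Lemma 3.** *Let $\mathbb S$ be $\mathbb S^N$ or $\Sigma$, and let $V>0$ be smooth on $\mathbb S$. Suppose that $\min_{\overline D_\lambda\cap\mathbb S}q_\lambda\ne0$ for all $p\in\Sigma$ and $\lambda\in(0,1)$. Then $V$ is constant on $\Sigma$.*

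*Proof.* Let $L$ be a Lipschitz constant of $\log V$ for the chordal distance. We have $|\Phi(x)-x|^2=r^2(1-\lambda^2)/(1+\lambda r)$. So for $\lambda\ge1/2$ and $r>0$,
$$\log(V_\lambda/V)\ge\log(1+r/2)-L\min\{2,\,r\sqrt{1-\lambda^2}\}.$$
When $\lambda$ is close to $1$, the right side is nonnegative for every $r>0$. The minimum in the statement is continuous in $\lambda$ and never zero, so it is positive on $(0,1)$.

Letting $\lambda\to0$ gives $V(x-2(x\cdot p)p)\ge V(x)$ whenever $x\cdot p<0$. Replacing $p$ by $-p$ gives equality. These reflections generate $O(N)$. ∎

**Lemma 4.** *Let $f(s,v)$ be smooth and strictly increasing in $v$. Suppose that $V>0$ is smooth on $\mathbb S^N$, that $W[V]\in\Gamma_k$, and that $V^k\sigma_k(W[V])=f(z/V,V)$. Then $V$ is constant on $\Sigma$.*

*Proof.* For $\lambda>0$, (9) gives, on $D_\lambda$,
$$V_\lambda^k\sigma_k(W[V_\lambda])=f\Big(\frac z{V_\lambda},\frac{V_\lambda}{1+\lambda r}\Big)<f\Big(\frac z{V_\lambda},V_\lambda\Big).$$
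By (6), $W\in\Gamma_k$ on the whole segment from $V$ to $V_\lambda$. Hence $w=V_\lambda-V$ satisfies a uniformly elliptic inequality $a^{ij}w_{ij}+b^iw_i+cw<0$ with bounded coefficients.

If $w\ge0$ on $D_\lambda$, the strong maximum principle and Hopf's lemma give $q_\lambda>0$ on $\overline D_\lambda$. So Lemma 3 applies. ∎

The lemma imposes no monotonicity on $f$ in its first variable. This allows $f$ to concentrate at the equator.

## 4. Proof of the inequality

**Proposition 5.** *Let $l\in\{k-1,k\}$, and let $\Lambda$ be smooth on $(0,\infty)$ with $\Lambda'>0$. Put $\mathcal J=\mathcal E-\Lambda(A)$. For every $V\in\mathcal K_l$ and $\varepsilon>0$, there is a $C^2$-continuous path in $\mathcal K_l$ from $V$ to a multiple of $1+z$ along which $\mathcal J\le\mathcal J(V)+\varepsilon$.*

Take $l=k-1$ and $\Lambda=\Lambda_0$. The endpoint is flat, so $0\le\mathcal D(V)+\varepsilon$. This proves the inequalities of Theorem 1. The rest of this section proves the proposition.

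### Step 1. Doubling

Moving a short distance along $V+t(2+z)$, we may assume that $V\in\mathcal K_l^\circ$. Extend $V$ smoothly a little past $\Sigma$, keeping $W\in\Gamma_l$. Let $V^*$ be its reflection in $\Sigma$.

Since $H>0$, we have $V-V^*\ge cz$ for small $z\ge0$. So $\max_\eta(V,V^*)$, defined near $\Sigma$, equals $V$ for $z\ge C\eta$. It therefore extends to a smooth even function $V^\eta$ on $\mathbb S^N$ with $W[V^\eta]\in\Gamma_l$.

Consider the segment from $V$ to $V^\eta|_X$, which lies in $\mathcal K_l$.

- Its velocity is $O(\eta)$ and is supported in $\{z\le C\eta\}$.
- Along it, $W$ is a bounded matrix plus a rank-one matrix of size $O(1/\eta)$. Since $\sigma_k$ is affine in rank-one directions, $\sigma_k=O(1/\eta)$.
- On $\Sigma$ the function changes only by a constant $O(\eta)$, and $H$ stays bounded. So $H_k=O(1)$ by (2).

By (8), $\mathcal J$ changes by $O(\eta)$ along the segment. We may therefore start from a smooth even function $V_0$ on $\mathbb S^N$ with $W[V_0]\in\Gamma_l$. Even functions have $H=H_k=0$.

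### Step 2. Regularizing the area

Fix $0<m<\min V_0$ and $M>\max V_0$. Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(0,m/2]$ and $\beta=1$ on $[m,\infty)$. Let $b\ge0$ be smooth, even and supported in $[-1,1]$, with $\int_0^1b=1$. Put $b_\delta=\delta^{-1}b(\cdot/\delta)$. For small $\delta>0$ define
$$A_\delta(V)=\frac n\omega\int_X\int_{V(x)}^\infty\beta(s)\,b_\delta(z/s)\,\frac{ds}{s^{N+1}}\,dx,$$
$$\mathcal J_\delta(V)=\mathcal E(V)-\Lambda(A_\delta(V))+\int_X\int_0^{V(x)}\Big(\frac sM\Big)^{1/\delta}\frac{ds}{s^{N+1}}\,dx.$$

In coordinates $(\theta,z)\in\Sigma\times[0,1)$ we have $dx=(1-z^2)^{(n-1)/2}d\theta\,dz$. Also $s^{-1}b_\delta(z/s)=b_{\delta s}(z)$. Dominated convergence therefore gives
$$\mathcal J_\delta(V_0)\to\mathcal J(V_0)\qquad(\delta\to0).\tag{10}$$
If $V\le2M$, then $A_\delta(2M)\le A_\delta(V)\le(2/m)^n$, and $A_\delta(2M)\to(2M)^{-n}$. So $A_\delta(V)$ lies in a compact subset of $(0,\infty)$ that is independent of small $\delta$.

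We claim that every smooth even $V\le2M$ with $\sigma_1\ge0$ satisfies
$$\mathcal J(V)\le\mathcal J_\delta(V)+C\delta^{1/4},\tag{11}$$
with $C$ independent of $V$ and $\delta$. The condition $\sigma_1\ge0$ reads
$$\Delta\log V\ge\big(\tfrac N2-1\big)|\nabla\log V|^2-\tfrac N2.\tag{12}$$
Integrating over $\mathbb S^N$ gives $\int|\nabla\log V|^2\le C$.

The function $a(v)=n\int_v^\infty\beta(s)s^{-N}ds$ is at most $v^{-n}$ and is Lipschitz in $\log v$. Put $V_*(\theta)=\min_{0\le z\le\sqrt\delta}V(\theta,z)$. In $A_\delta$, the range $s>\delta^{-1/2}$ contributes at most $\delta^{n/2}$. In the remaining range the integrand vanishes unless $z\le\sqrt\delta$. Hence
$$A_\delta(V)\le\frac1\omega\oint a(V_*)\,d\theta+\delta^{n/2}\le A(V)+C\int_{\{0\le z\le\sqrt\delta\}}|\nabla\log V|+\delta^{n/2}.$$
By Cauchy–Schwarz, $A_\delta(V)\le A(V)+C\delta^{1/4}$. Since $\Lambda$ is increasing and locally Lipschitz, (11) follows.

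### Step 3. The flow

On even functions,
$$d\mathcal J_\delta[\varphi]=-\int_X\varphi\,V^{-N-1}\big(V^k\sigma_k(W)-f\big)\,dx,\tag{13}$$
where
$$f=\mu\,\beta(V)\,b_\delta(z/V)+(V/M)^{1/\delta}>0,\qquad \mu=\frac n\omega\Lambda'(A_\delta(V))>0.$$
Put $y=f^{1/k}/V$. Let $F=\sigma_k/\sigma_{k-1}$ if $l=k-1$, and $F=\sigma_k^{1/k}$ if $l=k$. On $\mathbb S^N$ we solve
$$\partial_tV=G(W[V],y),\qquad G(W,y)=F(W)-\frac{y^{l+1}}{\sigma_l(W)},\qquad V(0)=V_0.\tag{14}$$
For $l=k-1$ this speed is adapted from [GZ, GWW]. In both cases $G$ has the sign of $\sigma_k(W)-y^k$. So $\mathcal J_\delta$ is nonincreasing, by (13).

Write $\rho=\sigma_l^{1/l}$. The function $y^{l+1}\rho^{-l}$ is convex in $(y,\rho)$ and decreasing in $\rho$. Hence $G$ is jointly concave and homogeneous of degree one on $\Gamma_l\times(0,\infty)$. Its derivatives are
$$G^{ij}=F^{ij}+l(y/\rho)^{l+1}\rho^{ij}>0,\qquad G_y=-(l+1)(y/\rho)^l.$$
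Concavity and homogeneity give $\sum F^{ii}\ge F(I)$, $\sum\rho^{ii}\ge\rho(I)$ and $F\le C\sigma_1$. With $\tau=\sum G^{ii}$, we obtain
$$\tau\ge c,\qquad |G_y|\le C\tau^{l/(l+1)}\le C'\tau,\qquad G\le F\le C\sigma_1(W).\tag{15}$$

Equation (14) is parabolic, and the scalar $\mu$ is a smooth functional involving no derivatives of $V$. So a unique smooth solution with $W\in\Gamma_l$ exists for a short time, and it is even. We now prove estimates that are independent of time.

**Bounds for $V$.** At a spatial maximum $W\le\frac V2I$, and at a spatial minimum $W\ge\frac V2I$. The sign of $G(\frac V2I,y)$ is that of $2^{-k}\binom NkV^{2k}-f$. For small $\delta$ this is negative at $V=2M$ and positive at $V=m/2$. Therefore
$$m/2<V<2M.$$
By Step 2, $\mu$ stays in a compact subset of $(0,\infty)$. So $y$ is a smooth positive function of $(x,V,\mu)$, and these variables range over a compact set. In the rest of this step, constants may depend on $\delta$ and $V_0$.

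**Bound for $\Delta V$.** As in [Ch1], we bound first and second derivatives together. Put $\mathcal L\varphi=G^{ij}DW_V[\varphi]_{ij}$. Homogeneity and (7) give
$$(\partial_t-\mathcal L)V=yG_y,\qquad \mathcal L1\ge\tau/2.\tag{16}$$
Let $Z=|\nabla^2\log V|$. By (12), $|\nabla V|^2+|\nabla^2V|\le C(1+Z)$, and so $|\Delta y|\le C(1+Z)$. Bochner's formula and commutation of derivatives give
$$\Delta W=DW_V[\Delta V]-VZ^2I+O(|\nabla^2V|+|\nabla V|^2).$$
Apply $\Delta$ to (14). Joint concavity of $G$ and (15) give
$$(\partial_t-\mathcal L)\Delta V\le\tau\big(-VZ^2+C(1+Z)\big).$$

Suppose that $\Delta V/V$ attains its maximum $Q>0$ over $\mathbb S^N\times[0,t_1]$ at a positive time. At that point $Q\le C(1+Z)$, and
$$0\le(\partial_t-\mathcal L)(\Delta V-QV)\le\tau\big(-VZ^2+C(1+Z)\big).$$
This bounds $Z$ there, and hence $Q$. Thus $\Delta V\le C$. Since $\sigma_1(W)>0$, we conclude that
$$|\nabla V|\le C,\qquad\sigma_1(W)\le C,\qquad G\le C.$$
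We also have
$$|W|^2=\sigma_1^2-2\sigma_2\le C(1+|G|).\tag{17}$$
Indeed, $\sigma_2>0$ if $l\ge2$, while $\sigma_2=y^2+G\sigma_1$ if $l=1$.

**Bound for the speed.** We use a quotient of the type introduced by Tso [Ts]. Let $v=-\partial_tV\ge-C$. Since $|\dot\mu|\le C\sup|v(\cdot,t)|$,
$$(\partial_t-\mathcal L)v=-G_y\,\partial_ty\le C|G_y|\sup|v(\cdot,t)|.$$
The function $U=4V/m-1$ lies in $[1,C]$. By (16), $(\partial_t-\mathcal L)U\ge\tau/2-C|G_y|$.

Suppose that $v/U$ attains its maximum $Q\ge1$ over $\mathbb S^N\times[0,t_1]$ at a positive time. Then $\sup|v|\le CQ$, and at that point
$$0\le(\partial_t-\mathcal L)(v-QU)\le Q\big(C|G_y|-\tau/2\big).$$
By (15), this forces $\tau\le C$ there. Euler's identity and (17) then give
$$|G|=|G^{ij}W_{ij}+yG_y|\le C(1+|G|^{1/2}).$$
So $Q\le C$. Hence $|G|\le C$ and $|W|\le C$ everywhere.

**Convergence.** Since $y^{l+1}/\sigma_l=F-G\le C$, we have $\sigma_l\ge c$. So $W$ stays in a compact subset of $\Gamma_l$. The equation is uniformly parabolic and concave, and $\mu(t)$ is Lipschitz. The Krylov–Safonov, Evans–Krylov and Schauder estimates [Li, Wa] bound all derivatives, and the flow exists for all time.

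The monotone quantity $\mathcal J_\delta$ is bounded. So there are times $t_j\to\infty$ at which its derivative tends to zero and $V(t_j)$ converges smoothly to some $V_\infty$. By (13), $V_\infty$ solves $V^k\sigma_k(W)=f$ with a constant $\mu>0$. As $f>0$, we have $W[V_\infty]\in\Gamma_k$.

### Step 4. Conclusion

By (10) and (11), for small $\delta$ and all $t$,
$$\mathcal J(V(t))\le\mathcal J_\delta(V_0)+C\delta^{1/4}\le\mathcal J(V_0)+\varepsilon/2.$$
Follow the flow up to a large time $t_j$, and then the short segment to $V_\infty$.

By Lemma 4, $V_\infty$ equals a constant $v_0$ on $\Sigma$. Its ball-model factor is subharmonic, so $V_\infty\le v_0(1+z)$ on $X$. The segment from $V_\infty$ to $v_0(1+z)$ lies in $\mathcal K_k$, is pointwise nondecreasing, and has fixed boundary values. By (3) and (8), $\mathcal J$ does not increase along it. This proves Proposition 5. ∎

## 5. The equality case

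Let $V\in\mathcal K_{k-1}$ satisfy $\mathcal D(V)=0$. Since $V$ may lie on the boundary of the cone, the Euler–Lagrange equations need an argument.

**Lemma 6.** *We have $\sigma_k\equiv0$ and $H_k\equiv c_0$, where $c_0=\frac n\omega\Lambda_0'(A)>0$.*

*Proof.* Consider the linear functional
$$\ell(\varphi)=d\mathcal D_V[\varphi]=-\int\frac\varphi V\sigma_k\,dv_g+\oint\frac\varphi V(c_0-H_k)\,d\sigma_g.$$
It is nonnegative on the convex cone $\mathcal K_{k-1}$, and $\ell(V)=0$ by scaling.

If $\sigma_k>0$ at an interior point, then $W\in\Gamma_k$ nearby. Variations of both signs are allowed there, which forces $\sigma_k=0$, a contradiction. So $\sigma_k\le0$ everywhere.

Let $K=\{H_k\ge c_0\}\subset\Sigma$. It suffices to find $U\in\mathcal K_{k-1}^\circ$ with $U\le V$ on $X$ and $U=V$ on $K$. For then $0\le\ell(U)=\ell(U-V)\le0$. So $\ell$ attains its minimum at an interior point of the cone, and $\ell\equiv0$.

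Fix $0<a<\frac13\min V$ and put $U_2=(1-\varepsilon)V+\varepsilon a(2+z)$. Then $U_2\in\mathcal K_{k-1}^\circ$ and $U_2<V$. If $K$ is empty, take $U=U_2$.

Otherwise, $H>0$ on $K$ by (2). Choose $0<t<\min_KH$ and a smooth $\vartheta\ge0$ whose zero set is $K$. Put $U_1=V-tz-\vartheta^3$. On $K$,
$$W[U_1]=W[V]+\frac{2tH-t^2}{2V}I\in\Gamma_{k-1},\qquad \partial_zU_1=H-t>0.$$
So $U_1$ is positive and satisfies both strict conditions on an open neighborhood $O$ of $K$.

Off $K$ we have $U_1<V$. Hence $U_2>U_1$ on $X\setminus O$ for small $\varepsilon$. For small $\eta$, the function $U=\max_\eta(U_1,U_2)$ equals $U_2$ near $X\setminus O$, equals $V$ on $K$, and is at most $V$. By §2.4 it lies in $\mathcal K_{k-1}^\circ$. ∎

In particular $V\in\mathcal K_k$, and the next lemma completes the proof of Theorem 1. It is the theorem of X. Chen and Wei [ChW]. We include a different proof.

**Lemma 7.** *If $V\in\mathcal K_k$, $\sigma_k\equiv0$ and $H_k\equiv c_0>0$, then $V$ is flat.*

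*Proof.* We first record a comparison principle. Suppose that $W[V_1]\in\overline\Gamma_k$ and $\sigma_k(W[V_2])=0$ on a domain, and that $V_1\le V_2$ on its boundary. Then $V_1\le V_2$ inside. Otherwise, for small $\varepsilon$, the ratio $(V_1+\varepsilon)/V_2$ has an interior maximum $t$. At that point $tW[V_2]\ge W[V_1]+\frac\varepsilon2I\in\Gamma_k$, which is impossible.

By (2), $H>0$. Apply a Möbius map so that $\oint x\,d\sigma_g=0$. We verify the hypothesis of Lemma 3 on $\Sigma$. Suppose that it fails for some $p$ and $\lambda$. Put $w=V_\lambda-V$ and $D=D_\lambda\cap\Sigma$. Then $w\ge0$ on $D$, and by comparison $w\ge0$ on $\overline D_\lambda\cap X$.

If $w\equiv0$ on $D$, then the involution $\Phi$ preserves $d\sigma_g$. This gives the contradiction
$$0=\oint(x+\Phi(x))\cdot p\,d\sigma_g=\oint\frac{2\lambda(1-(x\cdot p)^2)}{(1-\lambda^2)(1+\lambda r)}\,d\sigma_g>0.$$
So $w\not\equiv0$ on $D$. Since $q_\lambda$ vanishes somewhere on $\overline D$, there is a cap $\{x\in\Sigma:x\cdot e>s\}\subset D$ on which $w>0$, with a boundary point $x_0$ where $w=0$ and $\bar\nabla w=0$. Here $e\in\Sigma$ and $|s|<1$. (If $w$ has no zero in $D$, take the cap to be $D$.)

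Fix $s'\in(s,1)$. For large constants $L$ and $\kappa$, put
$$\xi=x\cdot e-s-Lz,\qquad \varphi=\exp(\kappa\xi)-1,\qquad \Omega=\{x\in X:\xi\ge0,\ x\cdot e\le s'\}.$$
Both caps are centered on $\Sigma$, so $\Omega\subset\overline D_\lambda$. Also $z\le2/L$ on $\Omega$.

Choose $L$ so large that $w>0$ on $\Omega\cap\{x\cdot e=s'\}$ and
$$\nabla^2\xi-V^{-1}(\nabla V\cdot\nabla\xi)I>0\quad\text{on }\Omega.$$
This is possible because $\nabla V\cdot\nabla z=H>0$ on $\Sigma$. By (7), $DW_V[\varphi]>0$ on $\Omega$.

On $\Omega\cap\Sigma$ we have $\bar\nabla\xi\ne0$. So (3) and (4) give $DH_k[\varphi]\ge(c\kappa^2-C\kappa)\exp(\kappa\xi)$ for $\kappa\ge1$. Fix $\kappa$ large. Then, for small $\varepsilon>0$, the function $U=V+\varepsilon\varphi$ satisfies
$$W[U]\in\Gamma_k\ \text{ on }\Omega,\qquad H_k(U)>c_0(U/V)^{2k-1}\ \text{ on }\Omega\cap\Sigma.\tag{18}$$
It also satisfies $U\le V_\lambda$ at the points of $\Omega$ where $\xi=0$ or $x\cdot e=s'$.

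Suppose that $t=\max_\Omega U/V_\lambda>1$. By the comparison argument, the maximum is not interior. So it occurs on $\Sigma$, at a point with $s<x\cdot e<s'$. There $tV_\lambda$ touches $U$ from above, so both $\bar P$ and $H$ are at least as large for $tV_\lambda$ as for $U$. For each of the two metrics, the matrices in (2) lie in $\overline\Gamma_{k-1}$, where $\sigma_{k-1}$ is nonnegative and monotone. Hence
$$H_k(U)\le H_k(tV_\lambda)=c_0t^{2k-1}\le c_0(U/V)^{2k-1},$$
contrary to (18). Thus $w\ge\varepsilon\varphi$ on $\Omega$, which contradicts $\bar\nabla w(x_0)=0$.

By Lemma 3, $V$ equals a constant $v_0$ on $\Sigma$. Comparison in both directions gives $V=v_0(1+z)$. ∎

## 6. Proof of Theorem 2

We now use the ball model $g=V^{-2}dx^2$, with $\gamma\ge0$. Integrals are taken with respect to the standard measures. By (3) and (8), $\mathcal E$ is convex on $\mathcal K_k$. Put
$$R(V)=\mathcal E(V)-d\mathcal E_1[V-1]=\mathcal E(V)+h_k\oint(V-1).$$
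For normalized $V$,
$$\mathcal D=R-h_k\oint\Theta(V),\qquad \Theta(v)=v-1+\frac{v^{-n}-1}n.\tag{19}$$

### Step 1. Coercivity

This is the boundary version of the main estimate of [P]. Let $V_t=1+t(V-1)$. By (6),
$$P_t=tV_tW[V]+\frac{t(1-t)|\nabla V|^2}{2V}I.$$
The mean curvature of $V_t$ is at least $1-t$. Insert (1) and (3) into $R=\int_0^1(1-t)\mathcal E''dt$. This gives
$$R\ge c\int_{\mathbb B}V^{1-k}I_1(V)|\nabla V|^{2k}+c\oint I_2(V)|\bar\nabla V|^2,$$
where
$$I_1(v)=\int_0^1\frac{t^{k-1}(1-t)^k\,dt}{(1-t+tv)^{N+2}},\qquad I_2(v)=\int_0^1\frac{(1-t)^{2k-2}\,dt}{(1-t+tv)^{n+2}}.$$
For $v\le1$, restrict the integrals to $v/4\le1-t\le v/2$. For $v\ge1$, restrict them to $t\le1/(2v)$. In both cases
$$I_1\ge cv^{k-N-1},\qquad I_2\ge c(v^{-1}+v^{-\gamma-2}).$$
Note that $|\nabla u|=V^{-N/(2k)}|\nabla V|$. With $\varphi=2(\sqrt V-1)$, we obtain
$$R\ge c\Big(\int_{\mathbb B}|\nabla u|^{2k}+\oint|\bar\nabla u|^2+\oint|\bar\nabla\varphi|^2\Big).\tag{20}$$

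### Step 2. Full norms

Let $V$ be normalized, with $R$ small. Write $V^{-n}=E(u)$ and define $\Psi$ as follows.

- If $\gamma>0$, then $E(s)=(1+\frac\gamma{2k}s)^q$ with $q=2kn/\gamma>2k$. Put $\Psi(s)=|s|^q$.
- If $\gamma=0$, then $E(s)=e^{ns}$. Put $\Psi(s)=|s|^{2N}e^{n|s|}$.

By the Sobolev trace embedding, or its exponential version when $\gamma=0$, any $v$ with $\|v\|_{W^{1,2k}(\mathbb B)}^{2k}\le CR$ satisfies $\oint\Psi(v)=o(R)$ as $R\to0$.

Let $u_0$ be the mean of $u$ on $\Sigma$. The mean of $E(u)$ is $1$, so Jensen's inequality gives $u_0\le0$. Taylor's formula then gives
$$E(u_0+s)\le E(u_0)+E'(u_0)s+C(s^2+\Psi(s)).$$
Take $s=u-u_0$ and average over $\Sigma$. By (20) and Poincaré's inequality, $1\le E(u_0)+CR$. Hence $|u_0|\le CR$.

It follows that $\oint u^2\le CR$. So $|u|$, and therefore $|\varphi|$, is at most $C\sqrt R$ on at least half of $\Sigma$. Poincaré's inequality now gives
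$$\|u\|_{W^{1,2k}(\mathbb B)}^{2k}+\|u\|_{W^{1,2}(\Sigma)}^2+\|\varphi\|_{W^{1,2}(\Sigma)}^2\le CR.\tag{21}$$
Moreover,
$$\oint_{\{V<1/2\}}V^{-n}\le C\oint\Psi(u)=o(R).\tag{22}$$

### Step 3. Local stability

We claim that there are $R_0,c_1>0$ such that
$$\mathcal D\ge c_1R\quad\text{for all normalized }V\in\mathcal K_k\text{ with }R\le R_0.\tag{23}$$
Take any normalized sequence $V_j\in\mathcal K_k$ with $0<R(V_j)=\varepsilon_j^2\to0$. By (21), a subsequence of $\varphi_j/\varepsilon_j$ converges to some $\phi$, in $L^2(\Sigma)$ and almost everywhere.

On $\{V\ge1/2\}$ we have $\Theta(V)\le C\varphi^2$ and $|V^{-n}-1|\le C|\varphi|$. Also $V-1=\varphi+\varphi^2/4$ and $\Theta''(1)=N$. By (22) and dominated convergence, in $L^1(\Sigma)$,
$$\frac{V_j-1}{\varepsilon_j}\to\phi,\qquad\frac{V_j^{-n}-1}{\varepsilon_j}\to-n\phi,\qquad\frac{\Theta(V_j)}{\varepsilon_j^2}\to\frac N2\phi^2.\tag{24}$$
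By the normalization, $\phi$ is orthogonal to the spherical harmonics of degrees $0$ and $1$.

Let $\zeta$ be the projection of $\phi$ onto the harmonics of degree at most $d$. Extend it smoothly to $\mathbb B$ with $D^2\zeta\ge I$, by adding a large multiple of $|x|^2-1$ to any extension. Then $U_j=1+\varepsilon_j\zeta\in\mathcal K_k$ for large $j$. Convexity of $\mathcal E$ gives
$$R(V_j)\ge R(U_j)+(d\mathcal E_{U_j}-d\mathcal E_1)[V_j-U_j].\tag{25}$$
Let $\mathcal Q=-s_k\bar\Delta+(\gamma+1)h_k$. By (8) and (4),
$$R(U_j)=\frac{\varepsilon_j^2}2\oint\zeta\mathcal Q\zeta+O(\varepsilon_j^3),\qquad U_j^{-N}H_k(U_j)=h_k-\varepsilon_j\mathcal Q\zeta+O(\varepsilon_j^2).$$

We have $0\le\sigma_k(W[U_j])\le C\varepsilon_j^2$. Since $(V_j-1)_+$ is subharmonic, (24) gives $\int_{\mathbb B}(V_j-U_j)_+=O(\varepsilon_j)$. So the interior part of the last term of (25) is at least $-C\varepsilon_j^3$. Dividing (25) by $\varepsilon_j^2$ and passing to the limit gives
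$$1\ge\frac12\oint\zeta\mathcal Q\zeta+\oint(\phi-\zeta)\mathcal Q\zeta=\frac12\oint\zeta\mathcal Q\zeta.$$
On harmonics of degree at least two,
$$\mathcal Q\ge2Ns_k+(\gamma+1)h_k=h_k\Big(N+(2k-1)\frac{n+2}n\Big)\ge(N+3)h_k.$$
Letting $d\to\infty$ gives $\frac{h_k}2\oint\phi^2\le\frac1{N+3}$. By (19) and (24),
$$\lim_{j\to\infty}\frac{\mathcal D(V_j)}{R(V_j)}=1-\frac{Nh_k}2\oint\phi^2\ge\frac3{N+3}.$$
This proves (23). We take $R_0$ small enough that (21) also holds for $R\le R_0$.

### Step 4. Global stability

We use a continuity argument, as in [DEFFL, P]. Let $g\in\mathcal K_k$ be normalized with $R(g)>R_0$, and let $\kappa>\mathcal D(g)\ge0$.

Apply Proposition 5 with $l=k$ and $\Lambda(a)=\Lambda_0(a)+\kappa a^{\gamma/n}$. Since $\mathcal J(g)<0$, there is a path $g_s$ in $\mathcal K_k$ from $g$ to a flat metric along which $\mathcal J<0$. The normalizations $\hat g_s$ therefore satisfy
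$$\mathcal D(\hat g_s)=A(g_s)^{-\gamma/n}\mathcal D(g_s)<\kappa.$$
The continuous function $R(\hat g_s)$ starts above $R_0$ and ends at $0$. At a point where it equals $R_0$, (23) gives $\kappa>c_1R_0$. Hence $\mathcal D(g)\ge c_1R_0$. Together with (21) and (23), this proves Theorem 2. ∎
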